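\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rt}{\widetilde{\mathbb{R}}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Pin}{\mathrm{Pin}(2)}

\title[The Rokhlin invariant and roots of representation spheres]{The Rokhlin Invariant of Homology 3-Spheres and Roots of $\Pin$-Representation Spheres}
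\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manolescu disproved the Triangulation Conjecture by showing that a homology 3-sphere of Rokhlin invariant one cannot have order two in the homology cobordism group. We prove that such a homology sphere always has infinite order. As a geometric application, a closed topological manifold of dimension at least five is triangulable if and only if its Kirby--Siebenmann class is the reduction of an integral class.

Both results follow from a theorem in $\Pin$-equivariant stable homotopy theory: up to local equivalence, a quaternionic representation sphere has no roots of fractional dimension. The proof uses mod 2 complex $K$-theory, the transfer of the covering $S^2\to\RP^2$, and a total preorder on the local equivalence group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rokhlin's theorem and the triangulation problem}
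We start from a classical question.

\begin{quest}\label{q:triang}
Which closed topological manifolds are homeomorphic to simplicial complexes?
\end{quest}

In dimensions five and higher, the answer is governed by signatures of spin 4-manifolds. By Rokhlin's theorem \cite{Rok}, a closed smooth spin 4-manifold has signature divisible by 16. So if an oriented integral homology 3-sphere $Y$ bounds a smooth spin 4-manifold $W$, then
$$\mu(Y)=\operatorname{sign}(W)/8 \pmod 2$$
depends only on $Y$. This defines a homomorphism $\mu:\Theta\to\Z/2$ on the homology cobordism group $\Theta$. It takes the value one on the Poincar\'e sphere.

For a topological manifold $N$, let $\Delta(N)\in H^4(N;\Z/2)$ be the Kirby--Siebenmann class \cite{KS}.

\begin{thm}[Galewski--Stern \cite{GS}, Matumoto \cite{Mat}]\label{thm:GS}
A closed topological manifold $N$ of dimension at least five is triangulable if and only if $\Delta(N)$ lies in the image of
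$$\mu_*:H^4(N;\Theta)\longrightarrow H^4(N;\Z/2).$$
\end{thm}

The group $\Theta$ is not known, so this is not yet a criterion that one can evaluate. The missing information is the answer to the following question.

\begin{quest}\label{q:order}
Can a homology 3-sphere of Rokhlin invariant one have finite order in $\Theta$?
\end{quest}

Manolescu ruled out the smallest possible order.

\begin{thm}[Manolescu \cite{Man16}]\label{thm:Man}
A homology 3-sphere of Rokhlin invariant one does not have order two in $\Theta$.
\end{thm}

It follows that the order, if finite, is divisible by four. For Question~\ref{q:triang}, it follows that $Sq^1\Delta(N)=0$ is necessary for triangulability. Infinite order has been established for special classes of homology spheres. Saveliev \cite{Sav} treated Seifert fibered ones, and Lin--Ruberman--Saveliev \cite{LRS} treated those whose reduced monopole Floer homology lies on one side of the degree determined by the Fr{\o}yshov invariant. To our knowledge, Theorem~\ref{thm:Man} was the best result valid for all homology spheres. We answer Question~\ref{q:order}.

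\begin{thm}\label{thm:order}
Every integral homology 3-sphere of Rokhlin invariant one has infinite order in $\Theta$.
\end{thm}

In terms of intersection forms, Rokhlin's congruence $\operatorname{sign}(W)\equiv 0 \pmod{16}$ holds for every compact smooth spin 4-manifold $W$ whose boundary is a homology sphere of finite order. Theorem~\ref{thm:order} also settles Question~\ref{q:triang} in high dimensions.

\begin{cor}\label{cor:triang}
For a closed topological manifold $N$ of dimension at least five, the following are equivalent:
\begin{enumerate}
\item $N$ is triangulable;
\item $\Delta(N)$ is the reduction of a class in $H^4(N;\Z)$;
\item $\Delta(N)$ vanishes on the torsion subgroup of $H_4(N;\Z)$.
\end{enumerate}
\end{cor}

\begin{proof}
The homology of $N$ is finitely generated, so (2) and (3) are equivalent by the universal coefficient theorem. If (2) holds, apply to an integral lift the homomorphism $\Z\to\Theta$ that sends $1$ to the Poincar\'e sphere. Theorem~\ref{thm:GS} then gives (1).

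If (1) holds, then $\Delta(N)$ lifts to $H^4(N;\Theta)$, and hence to $H^4(N;\Gamma)$ for a finitely generated subgroup $\Gamma\subset\Theta$. By Theorem~\ref{thm:order}, $\mu|_\Gamma$ factors through the free abelian group $\Gamma/\mathrm{torsion}$. So it is the reduction of a homomorphism $\Gamma\to\Z$, and (2) follows.
\end{proof}

\begin{exam}
There are simply connected non-triangulable manifolds with $Sq^1\Delta=0$. Recall that $\pi_4B\mathrm{Top}\cong\Z\oplus\Z/2$, and that $\Delta$ is nonzero on the element of order two \cite{KS}. This element extends to a topological $\mathbb{R}^d$-bundle $\xi$, with $d$ large, over $P=S^4\cup_4e^5$. Pull $\xi$ back to the boundary of a regular neighborhood of $P$ in a Euclidean space of large dimension, and let $N$ be the fiberwise one-point compactification. The map $N\to P$ is 6-connected, and $\Delta(N)$ is the pullback of $\Delta(\xi)$. Thus $Sq^1\Delta(N)=0$, while $\Delta(N)$ is nonzero on $H_4(N;\Z)=\Z/4$.
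\end{exam}

\subsection{Seiberg--Witten theory and local equivalence}
Write $G=\Pin=T\cup jT$, where $T=S^1$. Let $\HH$ be the quaternionic representation of $G$, and let $\Rt$ be the sign representation of $G/T$.

Furuta \cite{Fur} showed that a closed smooth spin 4-manifold with intersection form $2pE_8\oplus q\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ gives rise to a stable $G$-map $S^{p\HH}\to S^{q\Rt}$ with prescribed behavior on fixed points. Hopkins--Lin--Shi--Xu \cite{HLSX} determined the pairs $(p,q)$ for which such a map exists, and deduced their $\frac{10}{8}+4$ inequality. In this picture, Rokhlin's theorem says that the exponent $p$ is an integer. For manifolds with boundary, spheres are replaced by more general complexes, and the exponent of $\HH$ can be a half-integer.

\begin{df}[\cite{Man16, Sto20}]\label{df:SWF}
A \emph{space of type SWF at level $\ell$} is a finite pointed $G$-CW complex $X_0$ such that $X_0^T$ is $G$-homotopy equivalent to $S^{\ell\Rt}$ and $G$ acts freely on $X_0\setminus X_0^T$. For $n\in\mathbb{Q}$, the triple $(X_0,\ell,n)$ stands for the formal desuspension $\Sigma^{-\ell\Rt-n\HH}X_0$. Triples are multiplied by smashing the spaces and adding the numbers.

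Suppose that $n-n'\in\Z$. A \emph{local map} from $(X_0,\ell,n)$ to $(X_0',\ell',n')$ is a pointed $G$-map
$$\Sigma^{a\Rt+b\HH}X_0\longrightarrow\Sigma^{a'\Rt+b'\HH}X_0',\qquad a+\ell=a'+\ell',\quad b+n=b'+n',$$
that restricts to a $G$-homotopy equivalence on $T$-fixed points. Additional suspensions by trivial representations are allowed. Two triples are \emph{locally equivalent} if there are local maps in both directions.
\end{df}

The following theorem is the only gauge theory that we use.

\begin{thm}[Manolescu \cite{Man16}, Stoffregen \cite{Sto20, Sto17}]\label{thm:Floer}
The Seiberg--Witten Floer spectrum of an oriented integral homology 3-sphere $Y$ is represented by a triple $(X_0,\ell,n)$ with
$$n\in\tfrac12\Z,\qquad 2n\equiv\mu(Y)\pmod 2.$$
Its local equivalence class depends only on the class of $Y$ in $\Theta$. Up to local equivalence, connected sum corresponds to the product of triples, and $S^3$ corresponds to $(S^0,0,0)$.
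\end{thm}

\subsection{Main theorem}
Suppose that $Y$ has order $r$ and $\mu(Y)=1$. By Theorem~\ref{thm:Floer}, the $r$-th smash power of $\Sigma^{-\ell\Rt}X_0$ is locally equivalent to $S^{rn\HH}$, although $n$ is not an integer. So we are led to a question about equivariant stable maps.

\begin{quest}
For which $r$ and $k$ does $S^{k\HH}$ have an $r$-th root up to local equivalence?
\end{quest}

\begin{thm}\label{thm:main}
Let $X_0$ be a space of type SWF at level $\ell$, let $r\geq 1$, and let $k\in\Z$. If the $r$-th smash power of $\Sigma^{-\ell\Rt}X_0$ is locally equivalent to $S^{k\HH}$, then $r$ divides $k$.
\end{thm}

The converse is clear. Theorem~\ref{thm:order} follows by taking $k=rn$: we conclude that $n\in\Z$, and so $\mu(Y)=0$.

\begin{rem}
Our results concern the congruence in the geography of spin 4-manifolds. They do not improve the inequality of \cite{HLSX} toward the $\frac{11}{8}$-Conjecture. We also do not decide whether $\Theta$ has torsion of Rokhlin invariant zero, or whether $\mu$ lifts to a homomorphism $\Theta\to\Z$ defined on the whole group.
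\end{rem}

\subsection{Summary of techniques}
Theorem~\ref{thm:Man} comes from an integer lift of $\mu$ that changes sign under orientation reversal. That lift is not additive, so the argument does not reach order four. We use an additive invariant together with an order relation.

\begin{enumerate}[leftmargin=*]
\item We define an integer $\delta(X)$ from $T$-equivariant mod 2 $K$-theory. It is an analogue of Fr{\o}yshov's invariant \cite{Fro}. It is additive and satisfies $\delta(S^{\HH})=2$, so the problem is to show that $\delta$ is even on roots of representation spheres. $K$-theory was used in $\Pin$-equivariant gauge theory in \cite{Fur, Man14}. Our reason for using it is that $j$ acts on the Euler class by $U\mapsto U+U^2+\cdots$. This makes the parity of $\delta$ visible in the action of $j$. In ordinary mod 2 cohomology, $j$ fixes $U$.

\item We define an operation $s$ using the transfer of the covering
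$$S(\HH)/T=S^2\longrightarrow\RP^2=S(\HH)/G.$$
The main identity, Proposition~\ref{prop:s}(3), expresses the first order part of the action of $j$ as a product of two values of $s$.

\item We use $j$ and $s$ to define a total preorder on local equivalence classes. The idea of ordering Floer complexes by whether a generator can be chosen to be a cycle comes from Hom \cite{Hom}. It was carried out for involutive complexes by Dai--Hom--Stoffregen--Truong \cite{DHST}, and Lemma~\ref{lem:first} is a $K$-theoretic form of their first order comparison. What is new is the second order condition involving $s$. The main identity shows both that the refined preorder is total and that it detects the parity of $\delta$.
\end{enumerate}

\subsection{Summary of contents}
Section~\ref{sec:outline} reduces Theorem~\ref{thm:main} to four steps and states the result of each. Section~\ref{sec:prelim} establishes the basic properties of $\delta$. Sections~\ref{sec:step1}--\ref{sec:step34} carry out the four steps.

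\section{Outline of Proof for Main Theorem}\label{sec:outline}

\subsection{Reduction to mod 2 $K$-theory}\label{subsec:setup}
From now on, a \emph{$G$-spectrum} is a finite spectrum with a $G$-action in the Borel sense, that is, a bundle of finite spectra over $BG$. We write $DX$ for the Spanier--Whitehead dual of $X$.

Let $K=KU/2$. We set the Bott class equal to one, so all groups below are $\Z/2$-graded vector spaces over $\F$. For a CW complex $Q$ with a map to $BG$, let $h(Q;X)$ denote the homotopy groups of the spectrum of sections over $Q$ of the bundle with fiber $K\wedge X$. Two cases are of particular use:
$$V(X)=h(\mathrm{pt};X)=K_*X,\qquad M(X)=h(BT;X).$$
We denote the restriction $M(X)\to V(X)$ by $m\mapsto\bar m$. The group $M(X)$ is a module over
$$\cO=M(S^0)=\F[[U]],\qquad U=[L]-1,$$
where $L$ is the tautological line bundle on $BT=\mathbb{C}P^\infty$.

The element $j$ acts on $M(X)$ by the deck transformation of $BT\to BG$, and on $V(X)$ by monodromy. Both actions are involutions, and they are compatible with restriction. The action on $M(X)$ is semilinear. Since $j$ takes $L$ to $L^{-1}$,
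\begin{equation}\label{eq:jU}
j(U)=U/(1+U).
\end{equation}
We put $\omega=1+j$. Then $\omega^2=0$.

Call a $G$-spectrum \emph{free} if it lies in the thick subcategory generated by $G_+$. A \emph{generic equivalence} is a map with free cofiber. We check in Section~\ref{sec:prelim} that generic equivalences induce isomorphisms on $M(-)[U^{-1}]$.

\begin{df}
An \emph{admissible spectrum} is a $G$-spectrum $X$ together with a finite zigzag of generic equivalences between $S^0$ and $X$. Let $g_X\in M(X)[U^{-1}]$ be the element that corresponds to $1$ under the zigzag. A $G$-map $f:X\to X'$ is \emph{admissible} if $f_*g_X=g_{X'}$. Let $\LL$ be the set of admissible spectra, where two are identified if there are admissible maps between them in both directions.
\end{df}

The Euler class $S^0\to S^{\HH}$ has cofiber $\Sigma S(\HH)_+$, so it makes $S^\HH$ admissible.

\begin{prop}\label{prop:delta}
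For an admissible spectrum $X$, the element $g_X$ is even and $j$-invariant, and there is a unique integer $\delta(X)$ such that
$$M(X)/\mathrm{torsion}=\cO\cdot U^{-\delta(X)}g_X.$$
The set $\LL$ is an abelian group under smash product, with $-[X]=[DX]$. The map $\delta:\LL\to\Z$ is a well-defined homomorphism, and $\delta(S^\HH)=2$.
\end{prop}

\begin{rem}
The integer $\delta$ can be odd. For instance, the cofiber of $G_+\to S^0$ is $T$-equivalent to $S^{\mathbb{C}}\vee\Sigma T_+$, and it has $\delta=1$.
\end{rem}

The following theorem provides the total preorder.

\begin{thm}\label{thm:cone}
There is a submonoid $\PP\subset\LL$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\PP$ contains $[S^{k\HH}]$ for every $k\in\Z$;
\item $\PP\cup(-\PP)=\LL$;
\item $\delta$ is even on $\PP\cap(-\PP)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
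Let $X=\Sigma^{-\ell\Rt}X_0$. The inclusion of the $T$-fixed points gives a generic equivalence $S^0\to X$, so $X$ is admissible. A local map restricts to a map of degree $\pm1$ between the $T$-fixed spheres. This restriction induces the identity on $M(-)$, because $T$ acts trivially and $2=0$. Hence local maps are admissible, and the hypothesis gives
$$r\xi=k[S^\HH]\quad\text{in }\LL,\qquad\text{where }\xi=[X].$$
By (ii), one of $\xi$ and $-\xi$ lies in $\PP$. By (i) and the identities
$$-\xi=(r-1)\xi-k[S^\HH],\qquad \xi=(r-1)(-\xi)+k[S^\HH],$$
so does the other. Therefore $\delta(X)$ is even by (iii). Since $r\delta(X)=2k$, the integer $r$ divides $k$.
\end{proof}

We prove Theorem~\ref{thm:cone} in four steps.

\subsection{Step 1: the operation $s$}
Define
$$\cH(X)=\frac{\ker(\omega:V(X)\to V(X))}{\omega V(X)},\qquad M_\omega(X)=\{m\in M(X)\mid\omega\bar m=0\}.$$
For $m\in M_\omega(X)$, let $[m]\in\cH(X)$ be the class of $\bar m$. The multiplication of $K$ gives products on $M$, $V$ and $\cH$. Evaluation $DX\wedge X\to S^0$ gives pairings $\langle-,-\rangle$, with values in $\cO$ for $M$, and in $\F$ for $V$ and $\cH$.

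\begin{prop}\label{prop:s}
There is a natural additive map $s:M_\omega(X)\to\cH(X)$ of odd degree with the following properties. For $m\in M_\omega(X)$, $m'\in M_\omega(X')$ and $p\in M_\omega(DX)$,
\begin{enumerate}
\item $s(mm')=s(m)\,[m']+[m]\,s(m')$;
\item $\langle s(p),[m]\rangle=\langle[p],s(m)\rangle$;
\item $\langle s(p),s(m)\rangle$ is the coefficient of $U$ in $\langle p,\omega m\rangle\in\cO$.
\end{enumerate}
\end{prop}

\subsection{Step 2: nonnegative classes form a monoid}
Let $X$ be admissible. A \emph{generator} of $X$ is an even element of $M(X)$ whose image generates $M(X)/\mathrm{torsion}$. Let $\cT(X)\subset M_\omega(X)$ be the subgroup of $\cO$-torsion elements, and set
$$\cB(X)=\{[m]\mid m\in\cT(X)\}\subset\cH(X).$$

\begin{df}
An admissible spectrum $X$ is \emph{nonnegative} if it has a generator $x\in M_\omega(X)$ with $s(x)\in\cB(X)$.
\end{df}

\begin{prop}\label{prop:monoid}
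Nonnegativity depends only on the class in $\LL$. The nonnegative classes form a submonoid $\PP\subset\LL$ that contains $[S^{k\HH}]$ for all $k\in\Z$.
\end{prop}

\subsection{Step 3: the preorder is total}

\begin{prop}\label{prop:total}
For every admissible spectrum $X$, at least one of $X$ and $DX$ is nonnegative.
\end{prop}

\subsection{Step 4: the parity of $\delta$}

\begin{prop}\label{prop:parity}
If $X$ and $DX$ are both nonnegative, then $\delta(X)$ is even.
\end{prop}

Propositions~\ref{prop:monoid}, \ref{prop:total} and \ref{prop:parity} together prove Theorem~\ref{thm:cone}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted mod 2 $K$-cohomology}
We use the following standard facts. See \cite{MS} for parametrized spectra.

\begin{enumerate}[label=(K\arabic*), leftmargin=*]
\item\label{K:prod} The spectrum $K$ has an associative, unital, $KU$-bilinear multiplication \cite{Str}. It gives natural associative products
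$$h(Q;X)\otimes h(Q;X')\longrightarrow h(Q;X\wedge X').$$
For $Q=BT$ they are $\cO$-bilinear and $j$-equivariant. The multiplication of $K$ is not commutative, and we never interchange two factors unless one of them comes from $KU$. Since $K_*$ is a graded field, $V(X\wedge X')\cong V(X)\otimes V(X')$, and the $j$-invariant pairing $V(DX)\otimes V(X)\to\F$ is perfect.

\item\label{K:AHSS} The skeletal filtration $F^\bullet h(Q;X)$ is multiplicative. It gives a multiplicative Atiyah--Hirzebruch spectral sequence whose $E_2$-page is the cohomology $H^*(Q;V(X))$ with local coefficients.

\item\label{K:tr} A double cover $\pi:\widetilde Q\to Q$ has a transfer $\pi_!:h(\widetilde Q;X)\to h(Q;X)$. It commutes with restriction to subcomplexes of $Q$, preserves the skeletal filtration, and induces the ordinary transfer on $E_2$-pages. The composite $\pi^*\pi_!$ is the sum of the identity and the deck transformation, and
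$$\pi_!(a\cdot\pi^*b)=\pi_!(a)\cdot b.$$

\item\label{K:Gysin} The Gysin sequence of the circle bundle $ET\to BT$ gives a short exact sequence
$$0\longrightarrow M(X)/UM(X)\longrightarrow V(X)\longrightarrow\ker\big(U:M(X)\to M(X)\big)\longrightarrow0,$$
in which the first map is $m\mapsto\bar m$.
\end{enumerate}

\subsection{Admissible spectra}
The spectral sequence for $BT$ has $E_2$-page $V(X)[U]$, so $M(X)$ is a finitely generated $\cO$-module. As a $T$-spectrum, $G_+$ is a wedge of two copies of $T_+$, and $(K\wedge T_+)^{hT}\simeq\Sigma K$. So $M(G_+)$ is finite. It follows that $M(-)[U^{-1}]$ vanishes on free spectra and inverts generic equivalences.

Consequently, if $X$ is admissible, then $M(X)[U^{-1}]$ is one-dimensional over $\cO[U^{-1}]$, with the even $j$-invariant basis element $g_X$. Since $\cO$ is a discrete valuation ring, the integer $\delta(X)$ exists and is unique.

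Free spectra are closed under smashing with any $G$-spectrum, because the action on $X$ can be untwisted in $G_+\wedge X$. They are closed under duality, because $D(G_+)\simeq\Sigma^{-1}G_+$. Thus zigzags of generic equivalences can be smashed and dualized, and $X\wedge X'$ and $DX$ are admissible whenever $X$ and $X'$ are. By naturality and induction along the zigzags, we have
\begin{equation}\label{eq:g}
g_{X\wedge X'}=g_Xg_{X'},
\end{equation}
and the symmetry $X\wedge X'\to X'\wedge X$, the evaluation $DX\wedge X\to S^0$ and the coevaluation $S^0\to X\wedge DX$ are admissible. Hence $\LL$ is an abelian group, and $-[X]=[DX]$.

Define graded subspaces
$$B(X)\subset A(X)\subset V(X),$$
where $A(X)$ is the image of $M(X)$ and $B(X)$ is the image of its torsion submodule.

\begin{lem}\label{lem:dual}
Let $X$ and $X'$ be admissible.
\begin{enumerate}
\item The quotient $A(X)/B(X)$ is one-dimensional and even. An even element $x\in M(X)$ is a generator if and only if $\bar x\notin B(X)$.
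\item We have $A(DX)=B(X)^\perp$ and $B(DX)=A(X)^\perp$.
\item If $p$ and $x$ are generators of $DX$ and $X$, then $\langle p,x\rangle$ is a unit of $\cO$.
\item If $x$ and $x'$ are generators of $X$ and $X'$, then $xx'$ is a generator of $X\wedge X'$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $M(X)$ as the sum of one copy of $\cO$, in even degree, and $t$ nonzero cyclic torsion modules. By \ref{K:Gysin},
$$\dim B(X)=t,\qquad\dim A(X)=t+1,\qquad\dim V(X)=2t+1,$$
and (1) follows. Since $\dim V(DX)=\dim V(X)$, the same dimensions occur for $DX$.

The pairing $M(DX)\otimes M(X)\to\cO$ vanishes when either argument is torsion, because $\cO$ is torsion-free. So $A(DX)\subset B(X)^\perp$ and $B(DX)\subset A(X)^\perp$. Counting dimensions proves (2).

In (3), the functional $\bar p$ vanishes on $B(X)$ but not on $A(X)$. So $\langle\bar p,\bar x\rangle=1$, and this is the constant term of $\langle p,x\rangle$.

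For (4), choose generators $p$ and $p'$ of $DX$ and $DX'$. Identify $D(X\wedge X')$ with $DX'\wedge DX$. By associativity,
$$\langle\bar p'\bar p,\bar x\bar x'\rangle=\big\langle\bar p',\langle\bar p,\bar x\rangle\bar x'\big\rangle=1.$$
So $\bar x\bar x'\notin B(X\wedge X')$ by (2), and we apply (1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:delta}]
It remains to prove the assertions about $\delta:\LL\to\Z$. An admissible map $X\to X'$ carries $\cO\cdot U^{-\delta(X)}g_X$ into $\cO\cdot U^{-\delta(X')}g_{X'}$, so $\delta(X)\leq\delta(X')$. Hence $\delta$ is well defined on $\LL$. It is additive by \eqref{eq:g} and Lemma~\ref{lem:dual}(4).

The Thom isomorphism identifies $M(S^\HH)$ with $\cO$. It identifies $g_{S^\HH}$ with the Euler class of $L\oplus L^{-1}$, which is a unit multiple of $U^2$. So $\delta(S^\HH)=2$.
\end{proof}

\section{Step 1: Proof of Proposition~\ref{prop:s}}\label{sec:step1}

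\subsection{Construction of $s$}
Take $EG=S(\infty\HH)$. The double cover $\pi:BT\to BG$ restricts to
$$\pi:S^2=S(\HH)/T\longrightarrow S(\HH)/G=\RP^2.$$
Here $S^2$ is the standard $\mathbb{C}P^1\subset\mathbb{C}P^\infty$, and the deck transformation is the antipodal map. Give $\RP^2$ its usual cell structure, and lift it to $S^2$. The preimage of $\RP^1$ is an equator $C\subset S^2$.

Write $V=V(X)$. The cellular cochain complex of $\RP^2$ with coefficients in $V$ is
$$V\xrightarrow{\ \omega\ }V\xrightarrow{\ \omega\ }V.$$
Thus $H^1(\RP^2;V)=\cH(X)$. The only possible higher differential in \ref{K:AHSS} goes from filtration $0$ to filtration $2$. Therefore
\begin{equation}\label{eq:F1}
F^1h(\RP^2;X)\big/F^2h(\RP^2;X)\cong\cH(X),
\end{equation}
with a shift of degree by one.

Let $m\in M_\omega(X)$. The restriction of $\pi_!m$ to the base point is $\omega\bar m=0$. So $\pi_!m|_{\RP^2}$ lies in filtration one.

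\begin{df}
Let $s(m)\in\cH(X)$ be the class of $\pi_!m|_{\RP^2}$ under \eqref{eq:F1}.
\end{df}

The map $s$ is additive, natural in $X$, and of odd degree.

\subsection{Proof of (1) and (2)}
We first compute $s$ on the equator. The spectral sequences of the circles $\RP^1$ and $C$ give exact sequences
\begin{gather*}
0\longrightarrow V/\omega V\longrightarrow h(\RP^1;X)\longrightarrow\ker\omega\longrightarrow0,\\
0\longrightarrow V\xrightarrow{\ e\ }h(C;X)\longrightarrow V\longrightarrow0.
\end{gather*}
In each, the surjection is restriction to the base point, and the subgroup is filtration one. On these subgroups, the transfer is the quotient map $V\to V/\omega V$.

\begin{lem}\label{lem:equator}
Let $m\in M_\omega(X)$, and choose $m_1\in h(\RP^1;X)$ that restricts to $\bar m$. Write
$$m|_C=\pi^*m_1+e(a),\qquad a\in V.$$
Then $\omega a=0$, and $a$ represents $s(m)$.
\end{lem}

\begin{proof}
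The group $K^0(\RP^1)=\F$ is detected at a point, where $\pi_!(1)$ restricts to $2=0$. So $\pi_!\pi^*m_1=\pi_!(1)\cdot m_1=0$. It follows that $\pi_!m|_{\RP^1}$ is the class of $a$ in $V/\omega V$. On the other hand, $\pi_!m|_{\RP^1}$ is the image of $s(m)$ under restriction from $\RP^2$ to $\RP^1$, which is the inclusion $\cH(X)\subset V/\omega V$.
\end{proof}

Now write $m|_C=\pi^*m_1+e(a)$ and $m'|_C=\pi^*m_1'+e(a')$. Since $F^2h(C;-)=0$, multiplicativity of the filtration gives
$$(mm')|_C=\pi^*(m_1m_1')+e(a\bar m'+\bar ma').$$
Lemma~\ref{lem:equator} now proves (1).

For (2), apply (1) to the product $pm$, and use naturality for the evaluation map. We obtain
$$s\big(\langle p,m\rangle\big)=\langle s(p),[m]\rangle+\langle[p],s(m)\rangle.$$
Both $M(S^0)$ and $\cH(S^0)$ are concentrated in even degree, and $s$ is odd. So the left side is zero.

\subsection{Proof of (3)}
Let $q$ be the generator of $H^1(\RP^2;\F)$. The spectral sequence for $K^*(\RP^2)$ collapses, so
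$$F^2K^*(\RP^2)=\F\cdot q^2.$$
We compute the class $\langle\pi_!p,\pi_!m\rangle|_{\RP^2}\in K^*(\RP^2)$ in two ways.

Both factors have filtration one. By \ref{K:AHSS}, the class is the cup product of $s(p)\in H^1(\RP^2;V(DX))$ and $s(m)\in H^1(\RP^2;V(X))$. An invariant vector $a$ defines a map of local systems out of the constant system $\F$, and this map takes $q$ to the class of $a$. So naturality of the cup product gives
\begin{equation}\label{eq:first}
\langle\pi_!p,\pi_!m\rangle|_{\RP^2}=\langle s(p),s(m)\rangle\,q^2.
\end{equation}

On the other hand, \ref{K:tr} gives
$$\langle\pi_!p,\pi_!m\rangle=\pi_!\langle p,\pi^*\pi_!m\rangle=\pi_!\langle p,\omega m\rangle.$$
The constant term of $\langle p,\omega m\rangle\in\cO$ is $\langle\bar p,\omega\bar m\rangle=0$. Let $c$ be its coefficient of $U$. Then its restriction to $S^2=\mathbb{C}P^1$ is $cU$. The class $U|_{S^2}$ generates $F^2K^*(S^2)=H^2(S^2;\F)$, and the transfer $H^2(S^2;\F)\to H^2(\RP^2;\F)$ is an isomorphism. Hence
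\begin{equation}\label{eq:second}
\langle\pi_!p,\pi_!m\rangle|_{\RP^2}=c\,q^2.
\end{equation}
Comparing \eqref{eq:first} with \eqref{eq:second} proves (3).\qed

\section{Step 2: Proof of Proposition~\ref{prop:monoid}}\label{sec:step2}

Suppose that $[X]=[X']$ in $\LL$, and let $f:X\to X'$ be admissible. Since $\delta(X)=\delta(X')$, the map $f_*$ is an isomorphism modulo torsion. So it takes generators to generators. It also takes $M_\omega(X)$ to $M_\omega(X')$ and $\cB(X)$ to $\cB(X')$, and it commutes with $s$. Thus $X'$ is nonnegative if $X$ is.

Next, let $X$ and $X'$ be any two nonnegative spectra. Choose generators $x\in M_\omega(X)$ and $x'\in M_\omega(X')$ with
$$s(x)=[b],\qquad s(x')=[b'],\qquad b\in\cT(X),\quad b'\in\cT(X').$$
The product $xx'$ lies in $M_\omega(X\wedge X')$, and it is a generator by Lemma~\ref{lem:dual}(4). By Proposition~\ref{prop:s}(1),
$$s(xx')=[bx'+xb'].$$
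Since $bx'+xb'\in\cT(X\wedge X')$, the spectrum $X\wedge X'$ is nonnegative.

Finally, $V(S^{k\HH})$ is one-dimensional and even. So $\omega$ vanishes on it, and $s$ vanishes on even elements. Hence $S^{k\HH}$ is nonnegative for every $k$, including $k=0$.\qed

\section{Steps 3 and 4: totality and parity}\label{sec:step34}

\subsection{Two lemmas of linear algebra}
Let $X$ be admissible, and abbreviate $V(X)$, $A(X)$, $B(X)$ to $V$, $A$, $B$. The operator $\omega$ on $V(DX)$ is the transpose of $\omega$ on $V$. So $\cH(DX)$ is dual to $\cH(X)$.

Let $\cA(X)$ be the image of $A\cap\ker\omega$ in $\cH(X)$. Note that $\cB(X)$ is the image of $B\cap\ker\omega$. If $x\in M_\omega(X)$ is a generator, then
\begin{equation}\label{eq:AB}
\cA(X)=\cB(X)+\F\cdot[x].
\end{equation}
In particular, $\cA(X)$ and $\cB(X)$ then have the same odd part.

\begin{lem}\label{lem:ann}
We have $\cA(DX)=\cB(X)^\perp$ and $\cB(DX)=\cA(X)^\perp$.
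\end{lem}

\begin{proof}
Let $W$ be $A$ or $B$. A functional on $\cH(X)$ that kills the image of $W\cap\ker\omega$ is a functional on $\ker\omega$ that kills
$$(W\cap\ker\omega)+\omega V=(W+\omega V)\cap\ker\omega.$$
It extends to a functional on $V$ that kills $W+\omega V$, that is, to an element of $W^\perp\cap\ker\omega$ in $V(DX)$. Conversely, every element of $W^\perp\cap\ker\omega$ defines such a functional. Now apply Lemma~\ref{lem:dual}(2).
\end{proof}

\begin{lem}\label{lem:first}
Either $M_\omega(X)$ contains a generator of $X$, or $M_\omega(DX)$ contains a generator of $DX$.
\end{lem}

\begin{proof}
Let $x$ be a generator of $X$. Suppose first that $\bar x=b+\omega v$, with $b\in B$ and $v\in V$. We may take $b$ and $v$ to be even. Then $\bar x+b$ lies in $A\setminus B$ and is killed by $\omega$. Any even lift of it to $M(X)$ is a generator in $M_\omega(X)$.

Otherwise, there is an even functional on $V$ that kills $B+\omega V$ and takes the value one on $\bar x$. It is killed by $\omega$, and by Lemma~\ref{lem:dual}(2) it lies in $A(DX)\setminus B(DX)$. Any even lift of it is a generator in $M_\omega(DX)$.
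\end{proof}

\subsection{Proof of Proposition~\ref{prop:total}}
The statement is symmetric in $X$ and $DX$, since $DDX\simeq X$. By Lemma~\ref{lem:first}, we may therefore assume that $X$ has a generator $x\in M_\omega(X)$. Consider the graded subspace
$$\cB(X)+s\big(\cT(X)\big)\subset\cH(X).$$

\smallskip
\noindent\textbf{Case 1: $[x]$ does not lie in this subspace.} We show that $DX$ is nonnegative. Choose an even functional on $\cH(X)$ that kills the subspace and takes the value one on $[x]$. By Lemma~\ref{lem:ann}, it equals $[p]$ for some even $p\in M_\omega(DX)$. Since $\langle\bar p,\bar x\rangle=1$, Lemma~\ref{lem:dual} shows that $p$ is a generator of $DX$.

For $m\in\cT(X)$, Proposition~\ref{prop:s}(2) gives
$$\langle s(p),[m]\rangle=\langle[p],s(m)\rangle=0.$$
So $s(p)$ kills $\cB(X)$. It also kills $[x]$, because $s(p)$ is odd and $[x]$ is even. By \eqref{eq:AB} and Lemma~\ref{lem:ann},
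$$s(p)\in\cA(X)^\perp=\cB(DX).$$

\smallskip
\noindent\textbf{Case 2: $[x]$ lies in this subspace.} We show that $X$ is nonnegative. Write $[x]=[b]+s(m)$, with $b,m\in\cT(X)$ and $b$ even. After replacing $x$ by the generator $x+b$, we have $[x]=s(m)$.

Let $p\in\cT(DX)$. By Proposition~\ref{prop:s}(2),
$$\langle[p],s(x)\rangle=\langle s(p),[x]\rangle=\langle s(p),s(m)\rangle.$$
By Proposition~\ref{prop:s}(3), this is a coefficient of $\langle p,\omega m\rangle\in\cO$. That pairing is zero, since $p$ is torsion. So $s(x)$ is killed by $\cB(DX)$, and Lemma~\ref{lem:ann} gives $s(x)\in\cA(X)$. Finally, $s(x)$ is odd, so it lies in $\cB(X)$ by \eqref{eq:AB}.\qed

\subsection{Proof of Proposition~\ref{prop:parity}}
Choose generators $x\in M_\omega(X)$ and $p\in M_\omega(DX)$ with $s(x)\in\cB(X)$ and $s(p)\in\cB(DX)$. By Lemma~\ref{lem:ann}, these two subspaces pair trivially. So $\langle s(p),s(x)\rangle=0$, and Proposition~\ref{prop:s}(3) shows that the coefficient of $U$ in $\langle p,\omega x\rangle$ is zero.

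We now compute this coefficient directly. Put $\delta=\delta(X)$. Modulo torsion, $x=uU^{-\delta}g_X$ for a unit $u\in\cO$. By \eqref{eq:jU}, we have $j(u)\equiv u\pmod{U^2}$ and $j(U^{-\delta})=(1+U)^\delta U^{-\delta}$. Since $g_X$ is $j$-invariant,
$$jx=\frac{j(u)}{u}(1+U)^\delta x\qquad\text{modulo torsion}.$$
It follows that
$$\langle p,\omega x\rangle\equiv\delta\,U\,\langle p,x\rangle\pmod{U^2}.$$
By Lemma~\ref{lem:dual}(3), $\langle p,x\rangle$ has constant term one. So the coefficient of $U$ is $\delta$ modulo 2, and $\delta$ is even.\qed

\medskip
This proves Theorem~\ref{thm:cone}, and with it Theorem~\ref{thm:main}, Theorem~\ref{thm:order} and Corollary~\ref{cor:triang}.

\end{document}
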